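# Sharp Thresholds for Approximating Unique Games Symmetrically

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine, up to a factor $1+o(1)$, how well Unique Games on $q$ labels can be approximated in fixed-point logic with counting (FPC). The best approximation ratio is $(2e+o(1))\frac{\ln q}{q}$. More generally, for every completeness $c$ between $\frac1{2\ln q}$ and any constant below $1$, we find the asymptotically exact soundness at which the gap problem ceases to be definable. The lower bounds are unconditional. They hold for translation constraints over any Abelian group, and against counting logic with polynomially many variables. The main new tool shows that the standard simplex is asymptotically the most noise-stable partition of Gaussian space into $q$ congruent parts.

## 1 Introduction

How well can an algorithm estimate the value of a unique game if it may never break the symmetry of its input? Atserias and Dawar [1] made such questions precise by asking for approximations definable in FPC, where lower bounds need no complexity assumption. Tucker-Foltz [2, §4.4] proved that for every $\alpha>0$ there is a $q=O(\alpha^{-2}\log\frac1\alpha)$ such that $\mathsf{UG}(q)$, the problem with $q$ labels, has no FPC-definable $\alpha$-approximation. He later obtained a $(\frac12,\frac13+\delta)$ gap [3], and Dawar and Molnár [4] lowered the soundness to any $\delta>0$.

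For polynomial time, the Unique Games Conjecture was recently proved by OpenAI [5]. The best ratio is therefore $\Theta(\frac{\log q}q)$ unless $\mathsf P=\mathsf{NP}$, by the hardness results of [6, 7] and the algorithm of Kindler, Kolla and Trevisan [8]. For fixed completeness, the algorithm of Charikar, Makarychev and Makarychev [9] matches [6, 7] up to a constant factor. Raghavendra [10] identifies these thresholds with an integrality gap, but does not evaluate it. To our knowledge, the leading constants were not known in either setting.

We determine them. Put

$$\sigma_q(c)=\frac{\Gamma\!\left(\frac1{1+c}\right)^2}{\sqrt{1-c^2}}\,(4\pi\ln q)^{-\frac c{1+c}}\;q^{-\frac{1-c}{1+c}},$$

and let $\frac1{2\ln q}\le c\le1-\eta$ for a fixed $\eta>0$. Consider the task of separating instances of value at least $c$ from instances of value at most $s$.

- FPC can do this for $s=(1-o(1))\sigma_q(c)$ (Theorem 3.3).
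- For $s=(1+o(1))\sigma_q(c)$, counting logic needs $n^{\Omega(1)}$ variables on instances of size $n$, so FPC cannot (Theorem 4.10).

In particular, the least $q$ for which the theorem of [2] holds is

$$q=(2e+o(1))\,\alpha^{-1}\ln\tfrac1\alpha\qquad\text{(Corollary 4.11).}$$

The quantity $\sigma_q(c)$ is the asymptotic noise stability of the standard simplex partition, computed in [11] (see also [6]). The soundness analysis of [6, 7] bounds each part of a partition separately, and for fixed $c$ this loses a constant factor. We remove the loss by exploiting the disjointness of the parts (Theorem 4.4). This gives an asymptotic form of the Standard Simplex Conjecture of Isaksson and Mossel [12] for congruent parts. Congruence matters: for parts that merely have equal measure, the conjecture fails for large $q$ (Proposition 4.5).

Section 3 gives the algorithm and Section 4 the lower bound. The latter needs the FPC version of the Unique Games Conjecture [2, §3.3] as a starting point. We obtain this by transferring the proof of [5], whose ideas are due to that paper.

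## 2 Preliminaries

Throughout, $\ell=\ln q$ and $\eta\in(0,\frac12]$ is fixed. For a correlation $\rho$ we write $\kappa=\rho/(1+\rho)$. Unless stated otherwise, $o(1)$ refers to $q\to\infty$ and is uniform in the instance, the dimension and $\rho\in[0,1-\eta/2]$. For large $q$,

$$\sigma_q(\rho)\ge\frac1q,\qquad \frac{d}{d\rho}\ln\sigma_q(\rho)=\frac{2\ell}{(1+\rho)^2}+O(\ln\ell).\tag{1}$$

### 2.1 Unique games and logic

A constraint $(u,v,\pi)$ of $\mathsf{UG}(q)$ joins two distinct variables. It is satisfied if the permutation $\pi$ maps the label of $u$ to that of $v$. We write $\operatorname{val}(U)$ for the largest fraction, or weight, of simultaneously satisfiable constraints. In a $\mathsf{GroupUniqueGames}$ instance the labels form an Abelian group and every $\pi$ is a translation.

As in [2], an unweighted instance is a structure with one binary relation for each $\pi$. An FPC-definable $\alpha$-approximation is an interpretation returning a number between $\alpha$ times the optimum and the optimum. Every such interpretation, and every FPC sentence, is invariant under $\equiv_{C^k}$ for some $k$. This equivalence holds exactly when Duplicator wins the $k$-pebble bijective game [13].

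The basic semidefinite relaxation assigns a vector $\mathbf b_{u,a}$ to each variable $u$ and label $a$. For each constraint, the inner products of the vectors at its two variables must be those of the label indicators under some distribution on pairs of labels. So the vectors at one variable are orthogonal, the numbers $\mu_{u,a}=\|\mathbf b_{u,a}\|^2$ sum to $1$ over $a$, and along a constraint

$$0\le\langle\mathbf b_{u,a},\mathbf b_{v,b}\rangle\le\min(\mu_{u,a},\mu_{v,b}).\tag{2}$$

The value $\operatorname{sdp}(U)\ge\operatorname{val}(U)$ is the maximum of the average, over constraints, of $\sum_a\langle\mathbf b_{u,a},\mathbf b_{v,\pi(a)}\rangle$. It can be defined in FPC to within any fixed additive error [14], [2, §3.2].

### 2.2 Gaussian space

Let $\gamma$ be the standard Gaussian measure, $\bar\Phi(x)=\gamma([x,\infty))$, and $T_\rho f(x)=\mathbb E f(\rho x+\sqrt{1-\rho^2}\,Z)$ with $Z\sim\gamma$. We use the following facts; see [15] for those without a citation.

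- **Hypercontractivity.** For $p\ge1$, $\|T_rf\|_p\le\|f\|_{1+r^2(p-1)}$. For $[0,1]$-valued functions, $\langle f,T_\rho g\rangle\le(\mathbb Ef\cdot\mathbb Eg)^{1-\kappa}$.
- **Log-Sobolev inequality.** $D(\nu\|\gamma)\le\frac12\mathbb E_\nu|\nabla\ln\frac{d\nu}{d\gamma}|^2$.
- **Borell's inequality** [16]. For $f,g\ge0$, the quantity $\langle f,T_\rho g\rangle$ does not decrease when $f$ and $g$ are replaced by nondecreasing functions of $x_1$ with the same distributions.
- **Slepian's inequality** [17]. For bounded nondecreasing $f,g$ on $\mathbb R$, the quantity $\langle f,T_\rho g\rangle$ is nondecreasing in $\rho$.
- **Royen's inequality** [18]. For origin-symmetric convex sets, $\gamma(\bigcap_i K_i)\ge\prod_i\gamma(K_i)$.

### 2.3 Two estimates

Let $D_\rho$ be the joint density of $(\bar\Phi(g),\bar\Phi(g'))$ for $\rho$-correlated standard Gaussians $g,g'$.

**Lemma 2.1.** *Fix $B$. For $v,v'\le\ell^B/q$,*

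$$D_\rho(v,v')\le(1+o(1))\,(1-\rho^2)^{-1/2}\,(4\pi\ell vv')^{-\kappa}.$$

*Asymptotic equality holds if also $v,v'\ge\ell^{-B}/q$.*

*Proof.* If $v=\bar\Phi(x)$ and $v'=\bar\Phi(x')$, then

$$D_\rho(v,v')=(1-\rho^2)^{-1/2}\exp\Big(\frac{\kappa(x^2+x'^2)}2-\frac{\rho(x-x')^2}{2(1-\rho^2)}\Big).$$

Now use $e^{x^2/2}=(1-o(1))/(\sqrt{2\pi}\,xv)$ and $x\ge(1-o(1))\sqrt{2\ell}$. In the smaller range, $x$ and $x'$ are both $\sqrt{2\ell}+o(1)$. ∎

Integrating gives, for fixed $M\ge1$ and $p,p'\in[\ell^{-B}/q,\ \ell^B/q]$,

$$\int_0^{Mp}\!\!\int_0^{Mp'}e^{-v/p-v'/p'}D_\rho\,dv'\,dv=(1+o(1))\,I_M^2\,\frac{\sigma_q(\rho)}q\,(q^2pp')^{1-\kappa},\tag{3}$$

where $I_M=\int_0^Me^{-u}u^{-\kappa}du\,/\,\Gamma(1-\kappa)\ge1-e^{-M}M^{-\kappa}$. The region where $v$ or $v'$ exceeds $\ell^2/q$ is negligible, so also

$$\int_0^1\!\!\int_0^1e^{-qv-qv'}D_\rho\,dv'\,dv\le(1+o(1))\frac{\sigma_q(\rho)}q.\tag{4}$$

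The next lemma says that rare events with convex complements are all avoided at least about as often as independent events would be. It is used in both the algorithm and the lower bound. The rotation in its proof is a classical device, and [19] gives other non-symmetric forms of Royen's inequality.

**Lemma 2.2.** *If $K_1,\dots,K_m$ are convex and $p_i=1-\gamma(K_i)$, then*

$$\gamma\Big(\bigcap_iK_i\Big)\ge e^{-\sum_i p_i}-\Big(2\sum_ip_i^{4/3}\Big)^{1/2}.$$

*Proof.* For independent Gaussian vectors $X,Y$, the points $(X\pm Y)/\sqrt2$ are independent Gaussian vectors. Given $X$, the set of $Y$ for which both points lie in $K_i$ is symmetric and convex. Its measure is at least $1-2p_i(X)$, where $p_i(X)=\Pr_Y[(X+Y)/\sqrt2\notin K_i]$.

By Royen's inequality and $0\le e^{-2p}-(1-2p)_+\le2p^2$,

$$\gamma\Big(\bigcap_iK_i\Big)^2\ge\mathbb E\prod_i(1-2p_i(X))_+\ge\mathbb E\,e^{-2\sum_ip_i(X)}-2\sum_i\mathbb E\,p_i(X)^2.$$

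The first term is at least $e^{-2\sum p_i}$ by Jensen's inequality. Hypercontractivity at correlation $\frac12$ gives $\mathbb Ep_i(X)^2\le p_i^{4/3}$. ∎

## 3 Approximating Unique Games in FPC

As explained in [2], an FPC algorithm need not round the relaxation itself. It returns a function of $\operatorname{sdp}(U)$, and rounding enters only the analysis. Our rounding is Gaussian, as in [8, 9], but it must lose no constant factor.

### 3.1 Rounding with given weights

**Lemma 3.1.** *Fix $B$ and let $c\in[0,1-\eta]$. Suppose each variable $u$ has at most $q$ labels, with orthonormal vectors $\hat{\mathbf b}_{u,a}$ and weights $0<p_{u,a}\le\ell^B/q$ of sum at most $1$. There is a random labelling with the following property. Let $u\ne v$, let $p_{u,a},p_{v,b}\ge\ell^{-B}/q$, and let $0\le\rho\le\langle\hat{\mathbf b}_{u,a},\hat{\mathbf b}_{v,b}\rangle$ with $|\rho-c|\le(\ln\ell)^2/\ell$. Then*

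$$\Pr[u\mapsto a,\ v\mapsto b]\ge(1-o(1))\frac{\sigma_q(\rho)}q\,(q^2p_{u,a}p_{v,b})^{1/(1+\rho)}.$$

*Proof.* Put $\tau=1-\ell^{-1/2}$ if $c\le\ell^{-2/3}$, and $\tau=1$ otherwise. Take standard Gaussians $g_{u,a}$ that are independent at each variable and have covariance $\tau\langle\hat{\mathbf b}_{u,a},\hat{\mathbf b}_{v,b}\rangle$ between distinct variables. Each variable takes the label minimising

$$\xi_{u,a}=\bar\Phi(g_{u,a})/p_{u,a}.$$

Fix the two labels $a,b$ and drop the variables from the notation. Let $\rho^*\ge\tau\rho$ be the correlation of $g_a$ and $g_b$. Fix a large constant $M$, and put

$$\Psi=\mathbb E\big[e^{-\xi_a-\xi_b};\ \xi_a,\xi_b\le M\big].$$

By Slepian's inequality, $\Psi$ is at least the integral (3) at any correlation in $[0,\rho^*]$. Since $(1-\tau)\rho\ell=o(1)$, it is at least $I_M^2-o(1)$ times the bound we want. So it suffices to show that $a$ and $b$ are both chosen with probability at least $(1-o(1))\Psi$, and then to let $M$ grow.

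For a competitor $a'$ of $a$, write $g_{a'}=s_{a'}G+\sqrt{1-s_{a'}^2}\,N_{a'}$. Here $G$ is the normalised component of $g_b$ orthogonal to $g_a$, and $N_{a'}$ is independent of $(g_a,g_b)$. If $\rho^*=1$, take $G=0$ and $s_{a'}=0$. Call $a'$ *exceptional* if $|s_{a'}|>\ell^{-2}$. There are at most $\ell^4$ such labels, because $\sum s_{a'}^2\le1$. Treat the competitors of $b$ in the same way.

*Ordinary competitors.* Condition on $g_a,g_b$ with $\xi_a,\xi_b\le M$. Outside an event of probability $O(q^{-50})$, we have $|G|\le10\sqrt\ell$, and likewise on the side of $b$. The conditional mean of an ordinary $g_{a'}$ is then $O(\ell^{-3/2})$, and its variance is at most $1$. So $a'$ beats $a$ with probability at most $(1+o(1))\xi_ap_{a'}+q^{-10}$.

These events are halfspaces. By Lemma 2.2, no ordinary competitor beats $a$ or $b$ with conditional probability at least $e^{-\xi_a-\xi_b}-o(1)$. Averaging gives $(1-o(1))\Psi$.

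*Exceptional competitors.* Suppose $\xi_a,\xi_b\le M$ and $a'$ beats $a$. Then $g_a,g_{a'},g_b\ge t$, where $\bar\Phi(t)=M\ell^B/q$. We show that this has probability $o(\Psi/\ell^4)$.

If $\rho^*\ge\frac12\ell^{-2/3}$, then (3) gives $\Psi\ge q^{-2}\exp(\Omega(\ell^{1/3}))$. Independence of $g_a$ and $g_{a'}$ bounds the probability by $q^{-2}\ell^{O(1)}$, which suffices.

Otherwise $\tau=1-\ell^{-1/2}$. Put $V=1+\frac2{1+\tau}\ge2+\frac12\ell^{-1/2}$. The Gaussian $g_a+(g_{a'}+g_b)/(1+\tau)$ has variance at most $V+2\rho^*$, and on our event it is at least $Vt$. The probability is therefore at most

$$e^{-t^2(V-2\rho^*)/2}\le q^{-2}\exp(-\Omega(\sqrt\ell)).$$

This suffices too, as $\Psi\ge q^{-2}\ell^{-O(1)}$. ∎

### 3.2 Choosing the weights

The vectors of the relaxation may have very different lengths. Weights proportional to $\mu^{(1+c)/2}$ make the bound of Lemma 3.1 insensitive to this. For $c\to0$ they become the square-root weights of [8].

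**Lemma 3.2.** *Let $\frac1{2\ell}\le c\le1-\eta$ and $\lambda=\max\big(\frac{2\ell}{(1+c)^2},\frac1c\big)$. Then*

$$\operatorname{val}(U)\ge(1-o(1))\,\sigma_q(c)\,\big(1+\lambda(\operatorname{sdp}(U)-c)-o(1)\big).$$

*Proof.* Note that $\lambda c\ge1$, that $\ell/2\le\lambda\le2\ell$, and that $\lambda=2\ell/(1+c)^2+O(1)$.

A *pair* $j$ is a constraint $(u,v,\pi)$ together with a label $a$. In an optimal solution of the relaxation, put $\mu_j=\mu_{u,a}$, $\nu_j=\mu_{v,\pi(a)}$ and $w_j=\sqrt{\mu_j\nu_j}$. Write the inner product of the two vectors as $w_j\rho_j$. Let $\sum_j$ denote the sum over labels, averaged over constraints, and put

$$y_j=w_j\big(1+\lambda(\rho_j-c)\big)\le\lambda w_j\rho_j.$$

Since $\sum_jw_j\le1$ and $\lambda c\ge1$, we have $\sum_jy_j\ge1+\lambda(\operatorname{sdp}(U)-c)$.

Discard the pairs with $y_j\le0$, with $\rho_j<\ell^{-2}$, or with $\min(\mu_j,\nu_j)<\ell^{-2}/q$. By (2) this lowers the sum by $O(1/\ell)$ at most. Each remaining pair has $\rho_j\ge c-1/\lambda$ and, by (2) again, $\ell^{-4}\le\mu_j/\nu_j\le\ell^4$. It suffices to find a random labelling that selects each remaining pair with probability at least $(1-o(1))\sigma_q(c)y_j$. Put $H=4+12/\eta$.

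*Light pairs: $\max(\mu_j,\nu_j)\le\ell^H/q$.* With probability $1-1/\ell$, apply Lemma 3.1 to the labels with $0<\mu_{u,a}\le\ell^H/q$, using the weights

$$p_{u,a}=(q\mu_{u,a})^{(1+c)/2}/q.$$

By concavity these sum to at most $1$. For a light pair take $\rho=\min(\rho_j,\ c+(\ln\ell)^2/\ell)$. By (1), the pair is selected with probability at least

$$(1-o(1))\,w_j\,\sigma_q(\rho)\,(qw_j)^{\frac{c-\rho}{1+\rho}}=(1-o(1))\,w_j\,\sigma_q(c)\,e^{\lambda(\rho-c)}.$$

Finally $e^{\lambda(\rho-c)}\ge1+\lambda(\rho_j-c)$. For $\rho=\rho_j$ this is convexity. Otherwise the left side exceeds $2\ell$, which bounds the right side.

*Heavy pairs.* With the remaining probability $1/\ell$, choose a uniformly random power of two $m\in[2,q]$. Keep the labels with $\mu_{u,a}\ge1/m$, of which each variable has at most $m$. Apply Lemma 3.1 with $m$ in place of $q$, weights $1/m$, and parameter $c'=c-1/\lambda$. If $m$ is below a suitable constant, choose independently and uniformly among the kept labels instead. In both cases, a remaining pair whose labels are kept is selected with probability $\Omega(\sigma_m(c')/m)$.

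For a heavy pair, consider the least $m$ that keeps both labels. Then $m\le2q\ell^{4-H}$ and $w_j\le2\ell^2/m$. Hence

$$\sigma_m(c')\ge(q/m)^{\eta/2}\sigma_q(c')=\Omega(\ell^6\sigma_q(c)).$$

This $m$ is used with probability $\Omega(\ell^{-2})$. So the pair is selected with probability $\Omega(\ell^2\sigma_q(c)w_j)$, which exceeds $\sigma_q(c)y_j$ because $y_j\le2\ell w_j$. ∎

**Theorem 3.3.** *Fix $\varepsilon>0$ and let $q$ be sufficiently large.*

1. *For every $c\in[\frac1{2\ln q},1-\eta]$, some FPC sentence holds in all $\mathsf{UG}(q)$ instances of value at least $c$, and in none of value at most $(1-\varepsilon)\sigma_q(c)$.*
2. *$\mathsf{UG}(q)$ has an FPC-definable $(2e-\varepsilon)\frac{\ln q}q$-approximation algorithm.*

*Proof.* Define in FPC an estimate of $s=\operatorname{sdp}(U)$ with error at most $q^{-2}$. For (1), accept if the estimate is at least $c-q^{-2}$, and apply Lemma 3.2.

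For (2), we may return a suitable multiple of the estimate, provided $\operatorname{val}(U)\ge(2e-o(1))\ell s/q$. We check this in three ranges, using Lemma 3.2 with $\eta=\frac12$.

- If $s\le\frac1{2e\ell}$, use $\operatorname{val}(U)\ge1/q$.
- If $\frac1{2e\ell}<s\le\frac1{2\ell}$, take $c=\frac1{2\ell}$. Then $\lambda=2\ell$ and $\sigma_q(c)=(e+o(1))/q$.
- If $s>\frac1{2\ell}$, take $c=\min(s,\frac12)$. Then $q\sigma_q(c)\ge\exp\big((2-o(1))\frac{c\ell}{1+c}\big)$. For $s\le\ell^{-1/2}$, conclude by $e^z\ge ez$. For larger $s$, this expression exceeds every power of $\ell$. ∎

## 4 Inapproximability of Unique Games

We first prove the Gaussian inequality that supplies the sharp soundness. We then show how to produce indistinguishable instances, and combine the two.

### 4.1 Symmetric partitions of Gaussian space

A *symmetric partition* is a tuple of functions $f_1,\dots,f_q:\mathbb R^n\to[0,1]$ with sum $1$, each obtained from $f_1$ by an orthogonal change of variables. Put $h_i=T_\rho f_i$ and $\sigma=\sigma_q(\rho)$. The *stability* of the partition is

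$$\operatorname{Stab}_\rho(f)=\sum_i\langle f_i,h_i\rangle\le\mathbb E\max_ih_i.$$

The plan is to show that this maximum is essentially no larger than it would be for independent $h_i$. Lemma 2.2 gives such a statement for convex functions. The $h_i$ need not be convex, but they are nearly so at small scales. The proof of this is in the spirit of Eldan's measure decompositions [20].

**Lemma 4.1.** *Let $g:\mathbb R^n\to[0,1]$ have mean $\mu>0$, and let $0<r\le\frac12$. There is a convex function $G$ with*

$$\|T_rg-G\|_1=O\big(r^2\mu\sqrt{\ln(1/\mu)}\big).$$

*Proof.* Let $m=\lfloor r^{-2}\rfloor$. Take independent Gaussian vectors $Z_0,\dots,Z_m$, and put $W=r(Z_1+\dots+Z_m)+\sqrt{1-mr^2}\,Z_0$. Let $Q$ be the probability measure with density $g(W)/\mu$. Under $Q$, each $Z_j$ with $j\ge1$ has density $T_rg/\mu$ with respect to $\gamma$.

Let $M_j=\mathbb E[g(W)\mid Z_1,\dots,Z_j]$, a function of $Z_1+\dots+Z_j$. For $0\le j<m$, the $Q$-law $\nu_j$ of $Z_{j+1}$ given $Z_1,\dots,Z_j$ has density $M_{j+1}/M_j$. Let $u_j$ be its mean, and put

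$$d_j=\mathbb E_QD(\nu_j\|\gamma),\qquad a_j=\tfrac12\mathbb E_Q|u_j|^2.$$

We have three relations.

- By the chain rule, $\sum_jd_j\le\ln(1/\mu)$.
- By direct computation, $d_j-a_j=\mathbb E_QD(\nu_j\|N(u_j,I))\ge0$.
- Gaussian integration by parts gives $u_j=\nabla_{Z_j}\ln M_j$ for $j\ge1$. So the log-Sobolev inequality gives $d_j\le a_{j+1}$.

Thus $a_0\le d_0\le a_1\le d_1\le\cdots$. For $k=\lfloor m/2\rfloor$ we get

$$\sum_{j<k}(d_j-a_j)\le d_k\le\tfrac2m\ln(1/\mu).$$

Hence some $j$ has $d_j-a_j=O(r^4\ln(1/\mu))$. By Pinsker's inequality, the convex function $G(z)=\mu\,\mathbb E_Q\exp(\langle u_j,z\rangle-|u_j|^2/2)$ has the required property. ∎

**Lemma 4.2.** *Let $F:\mathbb R^n\to[0,1]$ have mean $1/q$. Then*

$$q\langle F,T_\rho F\rangle\le(1+o(1))\,\sigma/\Gamma(2-\kappa)^2.$$

*Moreover, for each $\rho_0>0$ there are constants $C$ and $m>2$ such that, for $\rho\ge\rho_0$ and all $y>0$,*

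$$q\Pr[T_\rho F>y\sigma]\le C\max(y^{-2},y^{-m}).$$

*Proof.* Let $F'$ be $[0,1]$-valued with mean $\beta/q$. If $\beta\le\ell^2$, Borell's inequality and Lemma 2.1 give

$$q\langle F',T_\rho F\rangle\le q\int_0^{1/q}\!\!\int_0^{\beta/q}D_\rho\le(1+o(1))\frac{\sigma\beta^{1-\kappa}}{\Gamma(2-\kappa)^2}.$$

This proves the first claim. If $\beta>\ell^2$, hypercontractivity gives

$$q\langle F',T_\rho F\rangle\le q(\beta/q^2)^{1-\kappa}=O(\sigma\ell^\kappa\beta^{1-\kappa})=O(\sigma\beta^{1-\kappa/2}).$$

Now let $F'$ be the indicator of $\{T_\rho F>y\sigma\}$, so that $q\langle F',T_\rho F\rangle\ge y\sigma\beta$. Solving for $\beta$ and using $\kappa<\frac12$ gives the second claim. ∎

For a symmetric partition, put $\Lambda(y)=q\Pr[h_1>y\sigma]$.

**Lemma 4.3.** *For fixed $\rho_0,y,\varepsilon>0$ and all $\rho\ge\rho_0$,*

$$\Pr\big[\max_ih_i>(1+2\varepsilon)y\sigma\big]\le1-e^{-\Lambda(y)}+o(1).$$

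*Proof.* Put $L=y\sigma$. Fix a large constant $K$ and a small constant $\vartheta$, and let $\delta=K/\ell$. Write the Gaussian input as $X=\sqrt{1-\delta}\,X'+\sqrt\delta\,Z$. Given $X'$, we have $h_i(X)=T_rg_i(Z)$, where

$$g_i(z)=f_i\big(\rho\sqrt{1-\delta}\,X'+\omega z\big),\qquad\omega^2=1-\rho^2(1-\delta),\qquad r^2=\rho^2\delta/\omega^2=O(K/\ell).$$

The mean of $g_i$ is $\bar h_i=T_\rho T_{\sqrt{1-\delta}}f_i(X')$, to which the tail bound of Lemma 4.2 applies. Call $i$ *active* if $\bar h_i\ge\vartheta\sigma$.

*Inactive indices.* If $\bar h_i\ge q^{-3}$, hypercontractivity gives

$$\mathbb E[h_i^{m+1}\mid X']\le\bar h_i^{(m+1)/(1+mr^2)}\le e^{O(K)}\bar h_i^{m+1}.$$

The tail bound gives $\sum_i\mathbb E[(\bar h_i/\sigma)^{m+1};\ \bar h_i<\vartheta\sigma]=O(\vartheta)$. Indices with $\bar h_i<q^{-3}$ are handled by Markov's inequality. So the expected number of inactive $i$ with $h_i>L$ is at most $e^{O(K)}\vartheta+o(1)$.

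*Active indices.* Let $G_i$ be the convex approximation of $T_rg_i$ from Lemma 4.1, and put $e_i=\Pr[|h_i-G_i|>\varepsilon L\mid X']$. Then $e_i=O(r^2\sqrt\ell\,\bar h_i/L)$. The tail bound gives $\sum_i\mathbb E[\bar h_i;\ i\text{ active}]=O_\vartheta(\sigma)$. Hence $\mathbb E\sum_{i\text{ active}}e_i=o(1)$.

Given $X'$, the sets $K_i=\{z:G_i(z)\le(1+\varepsilon)L\}$ are convex. Their complements have measure $p_i\le p_i^0+e_i$, where $p_i^0=\Pr[h_i>L\mid X']$. We have $\mathbb Ep_i^0=\Lambda(y)/q$, and by hypercontractivity

$$\mathbb E(p_i^0)^{4/3}\le(\Lambda(y)/q)^{1+\delta/4}.$$

Since $\Lambda(y)=O(1)$ and $q^{-\delta/4}=e^{-K/4}$, summing over the active indices gives

$$\mathbb E\sum p_i\le\Lambda(y)+o(1),\qquad\mathbb E\sum p_i^{4/3}=O(e^{-K/4})+o(1).$$

By Lemma 2.2 and Jensen's inequality, $Z$ lies in every $K_i$ with probability at least $e^{-\Lambda(y)}-O(e^{-K/8})-o(1)$.

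On that event $\max_ih_i\le(1+2\varepsilon)L$, apart from the two kinds of exception counted above. Choose $K$ large and then $\vartheta$ small. ∎

**Theorem 4.4.** *Every symmetric partition has $\operatorname{Stab}_\rho(f)\le(1+o(1))\sigma_q(\rho)$, uniformly in $n$ and in $\rho\in[0,1-\eta]$.*

*Proof.* As $\Gamma(2-\kappa)\to1$ when $\rho\to0$, Lemma 4.2 lets us assume $\rho\ge\rho_0$ for a fixed $\rho_0>0$. Let $S=\operatorname{Stab}_\rho(f)$.

Integrate Lemma 4.3 over $y$. The integrand is dominated by $\min(1,O(y^{-2}))$, and $\varepsilon$ is arbitrary. So

$$S\le\mathbb E\max_ih_i\le\sigma\int_0^\infty\big(1-e^{-\Lambda(y)}\big)dy+o(\sigma).$$

Choose $V:\mathbb R^n\to[0,1]$, uniformly distributed, such that $h_1$ is a nonincreasing function of $V$. Put $\varphi=e^{-qV}$. Then

$$q\langle h_1,\varphi\rangle=\sigma\int_0^\infty\!\!\int_0^{\Lambda(y)/q}qe^{-qv}\,dv\,dy=\sigma\int_0^\infty\big(1-e^{-\Lambda(y)}\big)dy.$$

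By Borell's inequality and (4), $q\langle\varphi,T_\rho\varphi\rangle\le(1+o(1))\sigma$. Since $T_\rho$ is positive semidefinite and $q\langle f_1,T_\rho f_1\rangle=S$, the Cauchy–Schwarz inequality gives

$$S\le q\langle T_\rho f_1,\varphi\rangle+o(\sigma)\le\sqrt{(1+o(1))S\sigma}+o(\sigma).$$

The theorem follows. ∎

The Standard Simplex Conjecture [12] asserts that, for $\rho>0$, the simplex is the most stable partition into $q$ parts of equal measure. Its analogue for unequal measures is false [21]. The next observation, which we do not use later, shows why we assumed symmetry.

**Proposition 4.5.** *For each fixed $\rho\in(0,1)$ and all large $q$, some partition of $\mathbb R^{q-1}$ into $q$ parts of equal measure is more stable than the standard simplex.*

*Proof.* Fix a small $x>0$, and put $q'=\lceil(1-x)q\rceil$ and $M=\ln(1/x)$. For $i\le q'$, let part $i$ consist of the points $z$ such that $z_i$ is the largest of $z_1,\dots,z_{q'}$ and $\bar\Phi(z_i)\le v_0$. Choose $v_0$ so that these parts have measure $1/q$; then $q'v_0\to M$. Divide the rest of the space into equal parts arbitrarily.

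By (3), the stability is at least

$$q'\int_0^{v_0}\!\!\int_0^{v_0}(1-v-v')^{q'-1}D_\rho\ \ge\ (1-o(1))\,(1-xM^{-\kappa})^2\,(1-x)^{2\kappa-1}\,\sigma_q(\rho).$$

Since $0<\kappa<\frac12$, the product $(1-xM^{-\kappa})^2(1-x)^{2\kappa-1}$ exceeds $1$ for small $x$. The simplex is symmetric, so Theorem 4.4 bounds its stability by $(1+o(1))\sigma_q(\rho)$. ∎

### 4.2 The solution-lifted instance

We start from a linear system that is far from satisfiable, but whose small parts all look homogeneous. It is built from a chain complex, as are the systems of [22].

**Lemma 4.6.** *For every large $N$ there is a system of $O(N^2)$ equations over $\mathbb F_2$, each in six variables, and a vector space $\mathcal H$ of assignments with the following properties. No assignment satisfies more than $\frac34$ of the equations. Each set $S$ of at most $w=\Omega(N)$ variables has a coset $\operatorname{Sol}(S)$ of $\mathcal H|_S$ whose members satisfy all equations within $S$. For $S'\subseteq S$, the restriction of $\operatorname{Sol}(S)$ to $S'$ is $\operatorname{Sol}(S')$.*

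*Proof.* Take a $32N\times N$ matrix $M$ with three ones in each row, in which any $w=\Omega(N)$ rows are independent. A random matrix works: $s$ rows with sum zero meet at most $3s/2$ columns, and the expected number of such sets is at most $(C\sqrt{s/N})^s$ for an absolute constant $C$.

The variables are the $64N^2$ entries of an $N\times32N$ matrix $X$ and a $32N\times N$ matrix $Y$. The equations are the $1024N^2$ entries of

$$MX+YM^\top=b.$$

For random $b$, Hoeffding's inequality and a union bound give the bound $\frac34$. Let $\mathcal H$ consist of the pairs $(ZM^\top,MZ)$ with $Z\in\mathbb F_2^{N\times N}$.

Let $I$ be a set of at most $w$ row indices, and let $R$ be a right inverse of $M_I$. The equations indexed by $I\times I$ involve only the columns $X_I$ and the rows $Y_I$. They have the solution $(Rb_{I\times I},0)$. Every homogeneous solution $(X_I,Y_I)$ is the restriction of a member of $\mathcal H$, namely the one given by

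$$Z=X_IR^\top+RY_I+RM_IX_IR^\top.$$

So the solutions form a single coset of the restriction of $\mathcal H$.

Define $\operatorname{Sol}(S)$ by projecting this coset to $S$, where $I$ is the set of row indices occurring in $S$. The restriction of $\operatorname{Sol}(S)$ to $S'$ is contained in $\operatorname{Sol}(S')$. Both are cosets of $\mathcal H|_{S'}$, so they are equal. ∎

A *local labelling* of a weighted unique game gives each variable $x$ a set $S_x$, of size bounded independently of $N$, and a function from $\operatorname{Sol}(S_x)$ to the labels. Its *value* is the probability that a random constraint $(x,y,\pi)$ is satisfied by the labels computed from a uniform member of $\operatorname{Sol}(S_x\cup S_y)$. By Lemma 4.6, we may equally sample from $\operatorname{Sol}(S)$ for any larger set $S$ of size at most $w$.

The next construction is a variant of the label-lifted instance of [1, 2].

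**Lemma 4.7.** *Let $U$ have a fixed label set, size $\operatorname{poly}(N)$, and a local labelling of value $c$. For fixed $\xi>0$, there are unweighted instances $\mathbb A,\mathbb B$ of size $\operatorname{poly}(N)$, using only the permutations of $U$, such that*

$$\operatorname{val}(\mathbb A)\le\operatorname{val}(U)+\xi,\qquad\operatorname{val}(\mathbb B)\ge c-\xi,\qquad\mathbb A\equiv_{C^k}\mathbb B\ \text{ for some }k=\Omega(N).$$

*Proof.* Merge identical constraints. For a constraint $e=(x,y,\pi)$ of weight $\omega_e$, put $S_e=S_x\cup S_y$. Choose $R_e\subseteq[T]^2$ at random with density $\omega_e/|\operatorname{Sol}(S_e)|$. By Hoeffding's inequality, we can arrange that every rectangle contains its expected number of pairs up to an error of $2T^{3/2}$.

The variables of $\mathbb B$ are the triples $(x,u,i)$ with $u\in\operatorname{Sol}(S_x)$ and $i\in[T]$. For each $e$, each $u\in\operatorname{Sol}(S_e)$ and each $(i,j)\in R_e$, impose $\pi$ between $(x,u|_{S_x},i)$ and $(y,u|_{S_y},j)$. Define $\mathbb A$ in the same way, with $\mathcal H|_S$ in place of $\operatorname{Sol}(S)$.

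For a fixed labelling and fixed $e,u$, the satisfying pairs $(i,j)$ form a bounded union of disjoint rectangles. Take $T$ to be a large enough polynomial in $N$. The satisfied fraction is then within $\xi$ of the probability of satisfaction when $e$ is drawn by weight and $u,i,j$ are uniform.

In $\mathbb B$, the local labelling makes this probability $c$. In $\mathbb A$, choose a uniform $h\in\mathcal H$ and independent uniform indices $i_x$, and give $x$ the label of $(x,h|_{S_x},i_x)$. This is a random labelling of $U$, so the probability is at most $\operatorname{val}(U)$.

Let $k=\lfloor w/\max_x|S_x|\rfloor$. Duplicator maintains some $u\in\operatorname{Sol}(S)$, where $S$ is the union of the sets $S_x$ under pebbles. The invariant is that each pebbled $(x,h,i)$ in $\mathbb A$ is matched with $(x,h+u|_{S_x},i)$ in $\mathbb B$.

When a pebble is lifted, Duplicator restricts $u$ accordingly. For each $x$ separately, Duplicator extends $u$ to a member of $\operatorname{Sol}(S\cup S_x)$ and translates the elements over $x$ by this extension. This is a bijection that preserves the invariant. Translation by $u$ maps $\mathcal H|_{S_e}$ onto $\operatorname{Sol}(S_e)$ whenever $S_e\subseteq S$, so the pebbles always define a partial isomorphism. ∎

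**Lemma 4.8.** *For all $\varepsilon,\delta>0$ there is a label set over which, for every large $N$, some weighted bipartite unique game of size $\operatorname{poly}(N)$ has value at most $\delta$ and a local labelling of value at least $1-\varepsilon$.*

This is the reduction of [5] applied to the system of Lemma 4.6. The proof is in the appendix. Together with Lemma 4.7, it gives the FPC version of the Unique Games Conjecture.

### 4.3 FPC-inapproximability

We now apply the long code test of [6]. Fix $q$, an Abelian group $A$ of order $q$, and $c\in[0,1-\eta]$. Let $S^*$ be the supremum of $\operatorname{Stab}_c$ over all symmetric partitions into $q$ parts.

On $A^R$, the operator $T_\rho$ keeps each coordinate with probability $\rho$ and otherwise resamples it. Stability is defined as before. A map $F=(F_a)_{a\in A}$ from $A^R$ to probability vectors is *folded* if $F_{a+g}(x+g\mathbf 1)=F_a(x)$ for all $a,g,x$.

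**Lemma 4.9.** *For every $\xi>0$ there are $\epsilon,\tau>0$, independent of $R$, with the following property. If $F$ is folded and all influences of $T_{1-\epsilon}F_0$ are at most $\tau$, then $\operatorname{Stab}_c(F)\le S^*+\xi$.*

*Proof.* Write $T_{1-\epsilon}^2F_a$ as a multilinear polynomial $Q_a$ in an orthonormal basis of the mean-zero functions of each coordinate. The smoothing changes the stability by $O(\epsilon/(1-c))$. Substituting independent Gaussians for the basis functions leaves the stability unchanged, and preserves the identity $\sum_aQ_a=1$.

By the invariance principle [7, Theorem 3.20], after this substitution $\mathbb E\operatorname{dist}(Q_a,[0,1])^2\to0$ as $\tau\to0$, for fixed $q$ and $\epsilon$. So the nearest-point projection $f$ of $Q$ to the probability simplex is arbitrarily close to $Q$ in $L^2$.

Translation by an element of $A$ acts orthogonally on the mean-zero functions and permutes the $Q_a$ transitively. The projection commutes with permutations. Hence $f$ is a symmetric partition. Choose $\epsilon$ and then $\tau$ small. ∎

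**Theorem 4.10.** *Fix $\varepsilon>0$ and let $q$ be sufficiently large. For every $c\in[0,1-\eta]$ and every Abelian group $A$ of order $q$, there is a $\zeta>0$ such that the following holds for infinitely many $n$. There are unweighted $\mathsf{GroupUniqueGames}$ instances $\mathbb A,\mathbb B$ over $A$, with $n$ variables each, such that*

$$\operatorname{val}(\mathbb B)\ge c,\qquad\operatorname{val}(\mathbb A)\le(1+\varepsilon)\sigma_q(c),\qquad\mathbb A\equiv_{C^k}\mathbb B\ \text{ for some }k\ge n^\zeta.$$

*Proof.* Take a game from Lemma 4.8 with label set $[R]$ and errors $\varepsilon',\delta$. Give each right variable $u$ two tables $F_u,F'_u:A^R\to A$, both constrained by $F(x+g\mathbf 1)=F(x)+g$. The variables of the new game are one entry from each translation orbit of each table. The constraints come from the following test.

1. Choose a left variable $v$ by weight, and two independent constraints $(v,u,\pi)$ and $(v,u',\pi')$ at $v$.
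2. Choose a uniform $x\in A^R$ and a $c$-correlated copy $y$.
3. Accept if $F_u(x\circ\pi^{-1})=F'_{u'}(y\circ\pi'^{-1})$.

Each outcome is a translation constraint between distinct variables.

*Completeness.* Let both tables at $u$ return the coordinate named by the local label of $u$. This is a local labelling. Its value is at least $(1-2\varepsilon')(c+\frac{1-c}q)$, which exceeds $c$ for small $\varepsilon'$.

*Soundness.* Let $G_v(x)$ be the distribution of $F_u(x\circ\pi^{-1})$ over a random constraint at $v$, and define $G'_v$ likewise. These maps are folded. The acceptance probability is

$$\mathbb E_v\langle G_v,T_cG'_v\rangle\le\tfrac12\mathbb E_v\big(\operatorname{Stab}_c(G_v)+\operatorname{Stab}_c(G'_v)\big).$$

Suppose that, say, $\mathbb E_v\operatorname{Stab}_c(G_v)>S^*+2\xi$. By Lemma 4.9, a $\xi$ fraction of the $v$ have a coordinate $j$ of influence greater than $\tau$ on $T_{1-\epsilon}G_{v,0}$. Label $v$ by $j$.

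Influences are convex and at most $1$. So for a $\tau/2$ fraction of the constraints at such a $v$, the coordinate $\pi(j)$ has influence at least $\tau/2$ on $T_{1-\epsilon}\mathbf 1[F_u=0]$. Each $u$ has at most $2/(\epsilon\tau)$ coordinates of this influence. Labelling $u$ by a random one satisfies an expected weight of at least $\xi\epsilon\tau^2/4$. This is impossible for small $\delta$.

So the new game has value at most $S^*+2\xi$. Theorem 4.4 gives $S^*\le(1+o(1))\sigma_q(c)$. Take $\xi$ small and apply Lemma 4.7. ∎

**Corollary 4.11.** *The supremum of the $\alpha$ for which $\mathsf{UG}(q)$ has an FPC-definable $\alpha$-approximation algorithm is $(2e+o(1))\frac{\ln q}q$. The same holds for $\mathsf{GroupUniqueGames}$ over any Abelian group of order $q$. Equivalently, as $\alpha\to0$, the least $q$ admitting no such algorithm is $(2e+o(1))\,\alpha^{-1}\ln\frac1\alpha$.*

*Proof.* Theorem 3.3 gives the algorithm. For the converse, apply Theorem 4.10 with $c=\frac1{2\ell}$, where $\sigma_q(c)/c=(2e+o(1))\ell/q$. An FPC-interpretation returns the same number on $\mathbb A$ and $\mathbb B$ once $k$ is large, and the two instances have equally many constraints. For the last statement, note also that the ratio $1/q$ is always definable. ∎

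## 5 Conclusion

Across the range $\frac1{2\ln q}\le c\le1-\eta$, the definability threshold for Unique Games is $(1+o(1))\sigma_q(c)$. The worst ratio is attained at the lower end of this range.

Our rounding runs in randomised polynomial time, and the test of Section 4.3 is a polynomial-time reduction. With [5], the same thresholds therefore hold for randomised polynomial-time algorithms unless $\mathsf{NP}\subseteq\mathsf{BPP}$.

We have not determined the sharp gap for $c<\frac1{2\ln q}$ or for $c$ tending to $1$ with $q$, nor the exact threshold for any fixed $q$. The exponent $\zeta$ depends on $q$ and $c$, and we have made no attempt to optimise it.

## Appendix: Proof of Lemma 4.8 (nearly satisfiable games)

The argument follows [5]. We use a bipartite form of its test, for which the local labelling is immediate. All vector spaces are over $\mathbb F_2$. We rely on three results.

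**The latent alphabet gadget** [5]. For every $p>0$ there is an $r$ such that, for all large $d$, there are a finite space $V\supseteq K=\mathbb F_2^d$, a map $C:V\to K$ and a distribution $\nu$ on $V$ with these properties.

- $C(x+h)=C(x)+h$ for all $h\in K$.
- $\Pr[C(x+a)\ne C(x)]\le p$ for independent uniform $x$ and $a\sim\nu$.
- If $G\le V^*$ and $\dim(G|_K)\ge r$, then with probability at least $\frac18$ some member of $G$ is nonzero on $a\sim\nu$.

**Shortcode expansion** ([23], in the form of [24]). For every $\theta>0$ there are $r',\alpha>0$ with the following property. Suppose $S\subseteq\operatorname{Hom}(X,K)$ has density at most $\alpha$ in every *slice* $P+\operatorname{Hom}(X/Z,L)$ with $\dim Z+\operatorname{codim}L\le r'$. Then a random member of $S$ plus a random rank-one map lies in $S$ with probability less than $\theta$.

**Parallel repetition** [25]. If a projection game has value at most $1-\epsilon$, its $m$-fold repetition has value at most $(1-\epsilon')^m$, where $\epsilon'>0$ depends only on $\epsilon$.

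For each $p>0$ we construct a bipartite unique game of value at most $0.999$ with a local labelling of value at least $1-p$. The lemma follows by repeating it $m$ times, with $m$ depending only on $\delta$ and with $p=\varepsilon/m$.

Given $p$, take $r$ from the gadget. Put $\theta=2^{-r}/40$ and take the corresponding $r',\alpha$. Fix a large $d$ with $2^{r'-d}\le\alpha/4$ and $2^{-d}\le\theta/2$. Finally let $k$ be large. In this appendix, $o(1)$ refers to $k\to\infty$, uniformly in $N$.

### A.1 The game

Choose a tuple $U$ of $k$ independent equations from Lemma 4.6. Form $W$ by replacing each equation, independently with probability $\beta=k^{-2/3}$, by a random one of its variables.

Let $X_U$ be the space of vectors consisting of a bit $t$ and, for each equation, six bits whose sum is $t$ times its right-hand side. Define $X_W$ likewise, with one free bit in each replaced position. Let $\pi:X_U\to X_W$ be the projection.

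There are left tables $F_U:\operatorname{Hom}(X_U,V)\to K$ and right tables $F_W:\operatorname{Hom}(X_W,V)\to K$. All are constrained by $F(P+h\otimes t)=F(P)+h$ for $h\in K$, so the game has one variable for each orbit. Choose $P'\in\operatorname{Hom}(X_W,V)$ and $l\in X_U^*$ uniformly, choose $a\sim\nu$, and test

$$F_U(P'\pi+a\otimes l)=F_W(P').$$

This is a bipartite unique game of size $\operatorname{poly}(N)$.

A member of $\operatorname{Sol}(S)$, where $S$ is the set of variables in $U$, determines a vector $z\in X_U$ with $t(z)=1$. Put $F_U(P)=C(Pz)$, and define $F_W$ in the same way. Since $P'\pi z$ is uniform in $V$, this local labelling has value at least $1-p$.

### A.2 Soundness

Suppose some tables pass with probability at least $0.999$.

*Step 1: the map $P=P'\pi$ is nearly uniform given $U$.* Use $t$ and five bits per equation as coordinates on $X_U$. The coefficient of $t$ in $P$ is uniform and independent of the rest. The other coefficients form $k$ independent blocks, each uniform on $V^5$ with probability $1-\beta$. So the $\chi^2$-divergence from uniform is at most $(1+\beta^2|V|^5)^k-1=o(1)$.

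*Step 2: passing to ordinary rank-one noise.* Let $g_U(P)\in\mathbb R^K$ be the distribution of $F_W(P')$ given $U$ and $P$. Let $\mathcal N$ be the operator averaging over $P\mapsto P+a\otimes l$. Let $\mathcal N_0$ be the same operator with $a$ uniform in $K$. Norms below average over $U$ and uniform $P$.

Step 1 and Cauchy–Schwarz give $\|g\|\ge\|\mathcal Ng\|\ge0.998$. Define disjoint sets $S_y=\{P:g_U(P)_y>\frac12\}$ for $y\in K$, and put $s=(\mathbf 1_{S_y})_y$. Pointwise, $|g-s|^2\le1-|g|^2$. Hence $\|g-s\|\le0.064$ and $\|\mathcal Ns\|^2\ge0.87$.

A character of $\operatorname{Hom}(X_U,V)$ is an element of $X_U\otimes V^*$, whose components span some $G\le V^*$. Its eigenvalue is $\Pr_\nu[G(a)=0]$ under $\mathcal N$, and $2^{-\dim(G|_K)}$ under $\mathcal N_0$. As $(7/8)^2<0.77$, the function $s$ has Fourier mass at least $0.1$ on characters with $\dim(G|_K)<r$. Therefore $\langle s,\mathcal N_0s\rangle\ge4\theta$.

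*Step 3: many cosets contain a dense slice.* For $L\le K$ of codimension at most $r'$, call a coset $P+\operatorname{Hom}(X_U,L)$ *good* if it contains a set $\Sigma=P_0+\operatorname{Hom}(X_U/Z,L)$, with $\dim Z\le r'$, in which some $S_y$ has density greater than $\alpha$. Fix one choice of $(Z,\Sigma,y)$ for each good coset.

Delete all good cosets from the sets $S_y$, obtaining $s'$. No dense slice remains. Apply shortcode expansion within each coset of $\operatorname{Hom}(X_U,K)$. Allowing for the event $a\otimes l=0$, we get $\langle s',\mathcal N_0s'\rangle\le2\theta$. So the union of the good cosets has measure at least $\theta$, on average over $U$.

Choose $L$ uniformly and independently among the subspaces of codimension at most $r'$. Define

$$\Delta=\mathbf 1[P\in\Sigma]\,\big(\mathbf 1[F_W(P')=y]-\alpha/4\big)$$

if $P+\operatorname{Hom}(X_U,L)$ is good, and $\Delta=0$ otherwise. If $P$ were uniform, $\Delta$ would have mean at least $2^{-dr'}\alpha/4$ on each good coset. By Step 1, $\mathbb E\Delta\ge2\omega$ for some $\omega>0$ independent of $k$ and $N$.

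*Step 4: decoding.* Condition on $U$, $W$, $L$ and the coset $\mathcal C=P'+\operatorname{Hom}(X_W,L)$. These data determine the coset of $P$. With probability at least $\omega$, the conditional mean of $\Delta$ is at least $\omega$. Suppose this happens.

Expand $\mathbf 1[F_W=y]$ in characters $\chi$ of $K$. Those trivial on $L$ contribute at most $2^{r'-d}\le\alpha/4$. So some $\chi$ that is nontrivial on $L$ satisfies

$$\big|\mathbb E_{P'\in\mathcal C}\,\mathbf 1[P'\pi\in\Sigma]\,\chi(F_W(P'))\big|\ge\omega.$$

On $\mathcal C$, the condition $P'\pi\in\Sigma$ prescribes $P'$ on $\pi Z$. Its indicator is thus an average of signed characters with frequencies in $\operatorname{Hom}(L,\pi Z)$. Hence $\chi\circ F_W$ has a Fourier coefficient on $\mathcal C$ of magnitude at least $\omega$ at some frequency $J:L\to\pi Z$. The constraint on the table forces $(-1)^{t(Jh)}=\chi(h)$ for all $h\in L$. So $t(Jh)=1$ for some $h\in L$.

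Now consider two provers. The first sees $U$, $L$ and the coset of $P$, and outputs a uniform $z\in Z$ if that coset is good. The second sees $W$, $L$ and $\mathcal C$. It picks $\chi$ and $h\in L$ uniformly, samples $J$ according to the squared Fourier coefficients of $\chi\circ F_W$ on $\mathcal C$, and outputs $Jh$. Then

$$\Pr[\pi z=Jh\text{ and }t(z)=1]\ge\omega^3\,2^{-2d-r'}.\tag{5}$$

*Step 5: the contradiction.* Call a position *clean* if it was replaced and its bit has coefficient zero in $P'$. Positions are clean independently with probability $\beta/|V|$.

Condition on $L$, the set of clean positions, the coefficient of $t$ in $P'$, and the questions and coefficients in all other positions. Each prover's input is now a function of its own questions in the clean positions. These questions are independent rounds of the equation-versus-variable game. That game has value at most $1-\frac1{24}$, since every assignment violates a quarter of the equations.

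The event in (5) wins all of these rounds. By parallel repetition, its probability is at most $(1-\epsilon'\beta/|V|)^k=o(1)$. This contradicts (5) for large $k$. ∎
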